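\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,enumerate}
\usepackage{algorithm,algorithmic,thmtools,thm-restate}
\usepackage[colorlinks=true]{hyperref}

\declaretheorem[numberwithin=section]{theorem}
\declaretheorem[sibling=theorem]{lemma}
\declaretheorem[sibling=theorem]{proposition}
\declaretheorem[sibling=theorem,style=definition]{definition}

\newcommand{\E}{\mathbb{E}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\epsilon}
\newcommand{\norm}[1]{\lVert#1\rVert}
\DeclareMathOperator{\rem}{rem}
\DeclareMathOperator{\cl}{clip}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\err}{err}
\DeclareMathOperator{\polylog}{polylog}
\def\Extract{\textup{\texttt{Extract}}}
\def\Screen{\textup{\texttt{Screen}}}
\def\Lift{\textup{\texttt{Lift}}}
\def\Search{\textup{\texttt{Search}}}

\begin{document}

\title{Local Graph Clustering at the Cheeger Bound\\ with Nearly Linearly Many Queries}
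\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A local graph clustering algorithm starts from a vertex of an unknown set of volume $\gamma$ and conductance $\phi$, and looks for a comparable set while reading little of the graph. Known algorithms pay in one of two ways. Either the output has conductance $O(\sqrt{\phi\log\gamma})$, which is worse than the Cheeger bound, or it has conductance $O(\sqrt{\phi/\eps})$, and a factor $\gamma^\eps$ is lost both in its volume and in the number of queries.

We show that both losses can be avoided at once. From a single starting vertex, $\gamma\phi^{-2}\polylog\gamma$ queries suffice to find a set of volume $O(\gamma)$ and conductance $O(\sqrt\phi)$. The algorithm contains an offline search that takes time $2^{\gamma^\eps}$, for any fixed $\eps>0$; a polynomial time algorithm with this guarantee would refute the small set expansion hypothesis. The search is unnecessary if we are given $\gamma^\eps$ random vertices of the target set, and then the running time itself is nearly linear. We also show that $O(\gamma^{1/2+\eps}/\phi)$ queries suffice to detect such a set, again with only a constant loss in volume.

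The main tool is a procedure that recovers a sparse, slowly varying function from a few of its samples. It alternates signed random walk filters with resampling, and it removes a polynomial overhead in $\log\log\gamma$ rounds.
\end{abstract}

\section{Introduction}
Let $G=(V,E)$ be an undirected graph with degrees $d(v)\geq1$. For $S\subseteq V$ we write $\partial(S)$ for the number of edges with exactly one endpoint in $S$. The \emph{volume} and the \emph{conductance} of $S$ are
\[ \mu(S):=\sum_{v\in S}d(v),\qquad \phi(S):=\partial(S)/\mu(S). \]
The \emph{expansion profile} of $G$ records the least conductance among sets of volume at most $\gamma$, as a function of $\gamma$.

In \emph{local graph clustering}, the graph contains an unknown set $U$ with $\mu(U)\leq\gamma$ and $\phi(U)\leq\phi$, and we are given a typical vertex of $U$. The graph is accessed by \emph{queries}, each of which returns the degree, or a specified neighbor, of a vertex that we have already seen. The natural target is a set of volume $O(\gamma)$ and conductance $O(\sqrt\phi)$, as in Cheeger's inequality, found with about $\gamma$ queries.

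Spielman and Teng \cite{ST13} introduced the problem. Andersen, Chung and Lang \cite{ACL06} and Andersen and Peres \cite{AP09} obtained volume $O(\gamma)$ and nearly linear time, with a logarithmic factor under the square root of the conductance. Recent work \cite{WY26,CWY26,LXYZ26} improves the dependence of the running time on $\phi$, and keeps this factor. For instance, \cite{LXYZ26} finds conductance $O(\sqrt{\phi\log\gamma})$ in time $\gamma^{1+o(1)}$.

Oveis Gharan and Trevisan \cite{OT12}, and independently Kwok and Lau \cite{KL12}, removed the logarithm. They find conductance $O(\sqrt{\phi/\eps})$, but the volume of the output and the number of queries both become $\gamma^{1+O(\eps)}$. One can try to repair the volume afterwards with the subexponential time algorithm of Arora, Barak and Steurer \cite{ABS15,Ste10}, but this does not reduce the part of the graph that has been read. Chan, Kwok and Lau \cite{CKL17} showed that algorithms based on random walks and evolving sets cannot in general reach volume $O(\gamma)$ together with conductance $O(\sqrt\phi)$.

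This leaves open whether \emph{any} local algorithm can meet the target. We prove that one can. Throughout, $0<\eps\leq1/4$ is fixed and $C$ is an absolute constant. Constant factors in query and time bounds may depend on $\eps$, but the exponent in $\polylog$ does not.

\begin{restatable}{theorem}{thmlocal}\label{thm:local}
There is an algorithm that takes a vertex $v$, a target volume $\gamma\geq2$ and a target conductance $\phi\in(0,1)$, makes $O(\gamma\phi^{-2}\polylog\gamma)$ queries, and runs in time $O(\gamma\phi^{-2}\polylog\gamma+2^{\gamma^\eps})$. Every $U\subseteq V$ with $\mu(U)\leq\gamma$ and $\phi(U)\leq\phi$ has a subset $U'$ with $\mu(U')\geq\mu(U)/2$ such that, for $v\in U'$, with probability at least $2/3$ the output $S$ satisfies
\begin{enumerate}
\item $\phi(S)\leq C\sqrt{\phi\log(1/\eps)/\eps}$,
\item $\mu(S)\leq C\gamma$.
\end{enumerate}
\end{restatable}

To our knowledge, conductance $O(\sqrt\phi)$ was not previously known to be attainable with $\gamma\polylog\gamma$ queries, even for constant $\phi$ and with unlimited computation. For constant $\phi$ the query bound is optimal up to the polylogarithmic factor, since every admissible output may have $\Omega(\gamma)$ vertices.

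The term $2^{\gamma^\eps}$ is spent on guessing which of a few sampled vertices belong to the cluster. If such a sample is supplied, the whole algorithm is efficient.

\begin{restatable}{theorem}{thmseeds}\label{thm:seeds}
Suppose that $\mu(U)\leq\gamma$ and $\phi(U)\leq\phi$. Given $\gamma$, $\phi$, and $\lceil\gamma^\eps\rceil$ independent vertices of $U$, each drawn with probability proportional to its degree, one can find in time $O(\gamma\phi^{-2}\polylog\gamma)$, with probability at least $2/3$, a set $S$ with $\phi(S)\leq C\sqrt{\phi\log(1/\eps)/\eps}$ and $\mu(S)\leq C\gamma$.
\end{restatable}

Nothing is assumed about the internal connectivity of $U$, in contrast with \cite{ZLM13}. Flow based improvement algorithms \cite{AL08,OZ14} give a better conductance, but for a constant factor guarantee they need a seed set containing a constant fraction of $U$.

If we only want to know whether a good set exists, we can approximate the expansion profile without reading most of the set.

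\begin{restatable}{theorem}{thmprofile}\label{thm:profile}
There is an algorithm that takes $v,\gamma,\phi$, makes $O(\gamma^{1/2+\eps}/\phi)$ queries, and has the following behavior with probability at least $2/3$. It accepts if $v\in U'$, for $U$ and $U'$ as in Theorem~\ref{thm:local}. It rejects if every nonempty set of volume at most $C\gamma$ has conductance greater than $C\sqrt{\phi\log(1/\eps)/\eps}$.
\end{restatable}

The exponent $1/2$ is the usual birthday barrier for expansion testing \cite{GR02}. Small set expansion was studied in the property testing model by Li and Peng \cite{LP15}.

We remark on what is not achieved. The algorithm of Theorem~\ref{thm:local} does not run in polynomial time. A polynomial time algorithm with the same guarantee would refute the small set expansion hypothesis of Raghavendra and Steurer \cite{RS10,RST12}, and so would Theorem~\ref{thm:seeds} with a constant number of seeds, since those can be enumerated. We do not settle that hypothesis. Our results show that the remaining obstacle to a local Cheeger inequality is a computational one, and not the amount of the graph that must be read. We also lose a factor $\sqrt{\log(1/\eps)}$ in conductance against \cite{OT12}, and our dependence on $1/\phi$ is worse.

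\subsection{Techniques}
Let $H$ be a power of the lazy random walk, with a small multiple of $1/\phi$ steps. A walk of $k$ steps of $H$ leaves $U$, except with probability $e^{-\alpha k}$ for a small constant $\alpha$. It takes $k\approx\ln\gamma$ steps to spread over $U$, and this is the source of the factor $\gamma^\eps$ in earlier work.

We first undo the leakage by using a signed combination $Q_k$ of walks of about $k$ steps. This operator smooths like $H^k$, but it acts almost as the identity on slowly varying functions. Applied to $\gamma^{O(\alpha)}$ random vertices of $U$, it reproduces an approximation of the indicator of $U$. Otherwise one of the walks fails to spread, which gives a small non-expanding set by the argument of \cite{ABS15}. The coefficients of $Q_k$ have total absolute value $e^{\alpha k}$, so simulating it still takes $\gamma e^{O(\alpha k)}$ walks, most of which cancel. The overhead is still there.

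Our main technical result, Proposition~\ref{prop:lift}, removes it. With only $\gamma$ walks we cannot compute the function everywhere, but we can compute it accurately on a random $e^{-O(\alpha k)}$ fraction of its support. This is a much denser sample than the one we started with. Filling its gaps takes a filter of length $k/4$ only, and the shorter filter has a smaller overhead. After $\log\log\gamma$ rounds the overhead is polylogarithmic.

A constant error per round would be fatal. We therefore do not recover the indicator of $U$, but a filtered version of it. This function is within a small constant of the indicator, and it is both sparse and of low frequency up to an error $(\log\log\gamma)^{-2}$. Every round preserves it to that accuracy.

Finally, with a single starting vertex we do not know which of our samples lie in the cluster. We estimate a small table of transition probabilities by counting collisions. From this one table we can decide, for all subsets of the sample at once and with no further queries, which subsets describe a sparse function of low frequency.

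Several ingredients are borrowed. The bound on the escape probability is from \cite{OT12}, and the search over a low dimensional space follows \cite{ABS15}. Collision counting is due to Goldreich and Ron \cite{GR00}, and it was used to access spectral embeddings by Gluch et al.\ \cite{GKLMS21}. Combining forward and backward walks is standard in PageRank estimation \cite{LBG16}. Our filters are maximally flat filters \cite{Her71}. A doubly exponential schedule of a similar kind appears in adaptive sparse recovery \cite{IPW11}.

\section{Preliminaries}
\subsection{Notations}
For $f,g:V\to\mathbb{R}$ let $\langle f,g\rangle:=\sum_v d(v)f(v)g(v)$, $\norm{f}^2:=\langle f,f\rangle$, and $\norm{f}_1:=\sum_v d(v)|f(v)|$. A \emph{density} is a function $p\geq0$ with $\norm{p}_1=1$; it describes the distribution that picks $v$ with probability $d(v)p(v)$. The density of a point is $\be_v:=\one_v/d(v)$, so $\norm{\be_v}\leq1$ and $\langle f,\be_v\rangle=f(v)$. A function is \emph{explicit} if it is stored as the list of its nonzero values.

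For $\theta>0$ put $\tau_\theta(y):=\sign(y)\max(|y|-\theta,0)$ and $\cl_\theta(y):=y-\tau_\theta(y)$. Both maps are $1$-Lipschitz, and we apply them to functions pointwise. Note that $\norm{\cl_\theta f}^2=\sum_v d(v)\min(f(v)^2,\theta^2)\leq\theta\norm{f}_1$.

We often use the fact that the average $\bar Z$ of $N$ independent copies of a random vector $Z$ satisfies
\begin{equation}\label{eq:var}
\E\norm{\bar Z-\E Z}^2\leq\E\norm{Z}^2/N .
\end{equation}

\subsection{Random Walks}
Let $P:=(I+D^{-1}A)/2$ be the lazy random walk, where $A$ and $D$ are the adjacency and degree matrices. It is self-adjoint, $0\preceq P\preceq I$, and $P^t\be_v$ is the density of the $t$-step walk from $v$. Put
\[ \cE(f):=\langle f,(I-P)f\rangle=\frac12\sum_{\{u,v\}\in E}(f(u)-f(v))^2 . \]
Composing $f$ with a $1$-Lipschitz map does not increase $\cE(f)$. We use Cheeger's inequality in the following standard form: every nonzero $x\geq0$ has a nonempty level set $\{x>t\}$, $t\geq0$, of conductance at most $2\sqrt{\cE(x)}/\norm{x}$.

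Let $\rem(v,t,U)$ be the probability that the walk from $v$ stays in $U$ for $t$ steps.
\begin{proposition}[{Oveis Gharan, Trevisan \cite[Proposition 3.1 and its proof]{OT12}}]\label{prop:rem}
Let $\phi(U)\leq1/4$ and $t\geq1$. There is $U^t\subseteq U$ with $\mu(U^t)\geq\mu(U)/2$ such that $\rem(v,t,U)\geq\frac1{200}(1-3\phi(U)/2)^t$ for all $v\in U^t$.
\end{proposition}

\subsection{Parameters}\label{sec:par}
Let $\alpha:=\eps/400$, and let $\beta\in(0,\alpha)$ solve $\beta\ln(8e/\beta)=\alpha$. Then $1/\beta=O(\log(1/\eps)/\eps)$. Put
\[ r:=\lfloor10^{-7}\beta/\phi\rfloor,\qquad H:=P^r . \]
We call a nonempty set $S$ \emph{acceptable} if $\mu(S)\leq2\cdot10^6\gamma$ and $\phi(S)\leq7/\sqrt r$. For $r\geq1$ such a set meets the bounds of all three theorems.

Two cases are trivial. If $r=0$, the claimed bound on conductance exceeds $1$ for a suitable $C$, and any vertex of degree at most $\gamma$ is a solution. If $\gamma$ is below a constant $\gamma_0(\eps)$, we enumerate the connected sets of volume at most $\gamma$ that contain the starting vertex. This suffices, because the components of $G[U]$ of conductance at most $4\phi$ carry at least $3/4$ of $\mu(U)$, and we take $U'$ to be their union.

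So we assume that $r\geq1$ and that $\gamma$ is sufficiently large in terms of $\eps$. The notation $o(1)$ refers to $\gamma\to\infty$, uniformly in $G$ and $\phi$. After increasing $\gamma$ by a factor of at most $e$, we may assume that $k_0:=\ln\gamma$ is an integer. Let
\begin{gather*}
M_k:=e^{\alpha k},\qquad M:=M_{k_0}=\gamma^\alpha,\qquad k_*:=\lceil\alpha^{-1}\ln\ln\gamma\rceil,\\
\delta:=(\ln\ln\gamma)^{-2},\qquad \theta_0:=(\gamma\ln\gamma)^{-1/2},\qquad\theta_1:=0.1\,\gamma^{-1/2}.
\end{gather*}
In particular $M_k\geq\ln\gamma\geq1/\delta$ for all $k\geq k_*$.

\subsection{Low-Pass Filters}
For a polynomial $R=\sum_jR_jH^j$, let $|R|:=\sum_j|R_j|$ and $\bar R:=\sum_j|R_j|H^j$. Then $\norm{Rf}_1\leq|R|\norm{f}_1$. Define
\[ F_{k,b}:=\sum_{0\leq i\leq bk}\binom{4k}{i}(I-H)^iH^{4k-i},\qquad Q_k:=F_{k,\beta},\qquad B:=F_{\ell,\beta/4}, \]
where $\ell:=\lceil16\beta^{-1}\ln(1/\delta)\rceil$. For large $\gamma$ we have $\ell\leq k_*\leq k_0$.

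\begin{lemma}\label{lem:filter}
The following hold.
\begin{enumerate}[i)]
\item $0\preceq Q_k,B\preceq I$. Only powers $H^j$ with $3k\leq j\leq4k$ occur in $Q_k$, and $|Q_k|\leq M_k$. Hence $\norm{Q_k\be_v}\leq M_k\norm{H^k\be_v}$. Also $|B|\leq M_\ell=(\ln\ln\gamma)^{O_\eps(1)}$.
\item In operator norm, $\norm{(I-Q_k)B}\leq\delta$ for all $k\geq k_*$, and $\norm{(I-H)B}\leq1/300$.
\item $\norm{(I-B)f}^2\leq16\beta^{-1}\langle f,(I-H)f\rangle$ for every $f$.
\end{enumerate}
\end{lemma}
\begin{proof}
On an eigenvector of $I-H$ with eigenvalue $\lambda\in[0,1]$, the operator $F_{k,b}$ is multiplication by $\Pr[\mathrm{Bin}(4k,\lambda)\leq bk]$. For $b\leq\beta$ we have $|F_{k,b}|\leq\sum_{i\leq bk}\binom{4k}{i}2^i\leq(8e/b)^{bk}\leq M_k$. This gives (i).

By the Chernoff bounds, $I-Q_k$ has eigenvalue at most $e^{-\beta k/6}\leq\delta$ when $\lambda\leq\beta/8$, and $B$ has eigenvalue at most $e^{-\beta\ell/16}\leq\delta$ when $\lambda\geq\beta/8$. This gives (ii), since $\max(\beta/8,\delta)\leq1/300$. By Markov's inequality, $I-B$ has eigenvalue at most $16\lambda/\beta$. Together with $(I-B)^2\preceq I-B$, this gives (iii).
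\end{proof}

\section{Recovering a Non-Expanding Set from a Sketch}\label{sec:lift}
In this section we show that a short description of a sparse, slowly varying function can be turned into an acceptable set in nearly linear time.

\begin{definition}\label{def:tame}
An explicit function $s$ with at most $\gamma$ nonzero values and $\norm{s}_1\leq M^2\sqrt\gamma$ is \emph{tame} if $h:=Q_{k_0}s$ and $g:=Bh$ satisfy
\begin{equation}\label{eq:tame}
\norm{h}\leq3,\qquad\norm{g}\geq0.8,\qquad\norm{\cl_{\theta_1}g}\leq0.4,\qquad\norm{\cl_{\theta_0}g}\leq5\delta .
\end{equation}
It is \emph{strictly tame} if these hold with the bounds $2.1$, $0.9$, $0.3$ and $4\delta$, respectively.
\end{definition}

\begin{proposition}\label{prop:lift}
The procedure $\Lift(s)$ runs in time $O(\gamma r^2\polylog\gamma)$ and returns only acceptable sets. If $s$ is tame, it returns a set with probability $1-o(1)$.
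\end{proposition}

We begin with the rounding step. It is a sampling version of the argument of \cite{ABS15}.

\begin{lemma}\label{lem:extract}
There is a procedure $\Extract(a,k,K)$ that takes an explicit density $a$, an integer $k\geq1$ and $1\leq K\leq160000\gamma$, and returns either nothing or an acceptable set. Apart from reading $a$, it takes time $O(Kkr^2\polylog\gamma)$. It returns a set with probability at least $1-1/\ln\gamma$ whenever
\[ \norm{H^ka}^2\geq\max\bigl(1/K,\;e^{-10k}\norm{a}^2\bigr). \]
In particular, this holds for $\Extract(\be_w,k,e^k)$ if $k\leq k_0$ and $\norm{H^k\be_w}^2\geq e^{-k}$.
\end{lemma}
\begin{proof}
Let $p:=H^ka$, and let $\hat p$ be the empirical density of the endpoints of $\lceil100Kr\ln\gamma\rceil$ walks of $kr$ steps started from $a$. The procedure examines the level sets of $x:=\tau_{1/(8K)}\hat p$, and returns an acceptable one if there is one. The support of $x$ has volume at most $8K$, which gives the time bound.

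Since $P\succeq0$, the sequence $m_j:=\langle a,P^ja\rangle$ is log-convex. Therefore
\[ \frac{\langle p,Pp\rangle}{\norm{p}^2}=\frac{m_{2kr+1}}{m_{2kr}}\geq\Bigl(\frac{m_{2kr}}{m_0}\Bigr)^{1/(2kr)}\geq e^{-5/r}, \]
and $\cE(p)\leq5\norm{p}^2/r$. By \eqref{eq:var} and Markov's inequality, $\norm{\hat p-p}\leq0.1\norm{p}/\sqrt r$ with probability at least $1-1/\ln\gamma$. In that event
\[ \sqrt{\cE(x)}\leq\sqrt{\cE(\hat p)}\leq(\sqrt5+0.1)\norm{p}/\sqrt r,\qquad\norm{x}^2\geq\norm{\hat p}^2-\frac1{4K}\geq0.56\norm{p}^2 . \]
Cheeger's inequality gives a level set of conductance at most $7/\sqrt r$.
\end{proof}

A \emph{sketch of level $k$} is a pair $(R,s)$, where $R$ is a polynomial in $H$ of degree at most $8k$, the function $s$ is explicit, and $|R|\norm{s}_1\leq M_k^4\sqrt\gamma$. It represents the function $Rs$, which we access by two kinds of random walks. Both are defined for any pair $(R,s)$.

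For a \emph{forward sample}, pick $u$ from the density $|s|/\norm{s}_1$, pick $j$ with probability $|R_j|/|R|$, and walk $jr$ steps from $u$ to an \emph{endpoint} $w$. The sample is the vector $W\sign(R_js(u))\be_w$, where $W:=|R|\norm{s}_1$. Its mean is $Rs$, and its endpoint has density $\bar R|s|/W$.

For a \emph{backward sample at $w$}, pick $j$ in the same way and walk $jr$ steps from $w$ to a vertex $w'$. The sample is the number $Y_w:=|R|\sign(R_j)s(w')$. Then
\begin{equation}\label{eq:back}
\E Y_w=(Rs)(w),\qquad\E|Y_w|=(\bar R|s|)(w),\qquad\sum_wd(w)\,\E Y_w^2=|R|^2\norm{s}^2 .
\end{equation}

The procedure $\Screen(R,s,k)$ draws the endpoints $w$ of $\lceil e^k\ln\gamma\rceil$ forward samples, and calls $\Extract(\be_w,k,e^k)$ on each of them. Suppose that an endpoint has $\norm{H^k\be_w}^2>e^{-k}$ with probability more than $e^{-k}$. Then $\Screen$ finds an acceptable set with probability $1-O(1/\ln\gamma)$. Otherwise, since $\norm{H^k\be_w}\leq1$ always, a random endpoint satisfies
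\begin{equation}\label{eq:screen}
\E\norm{H^k\be_w}^2\leq2e^{-k} .
\end{equation}

The details of $\Lift$ are in Algorithm~\ref{alg:lift}. It stops as soon as some call to $\Extract$ returns a set, and outputs that set. It fails if it has to sample from the zero function. We use the convention $0/0=0$.

\begin{algorithm}[htb]
\caption{$\Lift(s)$}\label{alg:lift}
\begin{algorithmic}[1]
\STATE $R\leftarrow BQ_{k_0}$, $k\leftarrow k_0$.
\WHILE{$k':=\lceil k/4\rceil\geq k_*$}
\STATE $Q\leftarrow Q_{k'}$, $\Gamma\leftarrow M_k$.
\STATE Run $\Screen(R,s,k')$. Let $a$ be the average of $\lceil\gamma\rceil$ forward samples of $(R,s)$.
\STATE Run $\Screen(Q,a,k')$. Draw the endpoints $w_1,\dots,w_N$ of $N:=\lceil\gamma/\Gamma^{15}\rceil$ forward samples of $(Q,a)$.
\STATE For each $i$, draw $\lceil\Gamma^{15}\rceil$ fresh backward samples of $(Q,a)$ at $w_i$. Let $\hat b$ be their average and $\hat c$ the average of their absolute values. Put $\omega_i:=\tau_{\theta_0}(\hat b)/\hat c$.
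\STATE $s\leftarrow\frac{|Q|\norm{a}_1}{N}\sum_i\omega_i\be_{w_i}$, \ $R\leftarrow Q$, \ $k\leftarrow k'$.
\ENDWHILE
\STATE Let $a$ be the average of $\lceil\gamma M_k^9\rceil$ forward samples of $(R,s)$, and let $x:=\tau_{\theta_1}a$.
\STATE Run $\Extract(|x|/\norm{x}_1,\,1,\,160000\gamma)$.
\end{algorithmic}
\end{algorithm}

Fix a tame input, and let $g$ be as in Definition~\ref{def:tame}. By \eqref{eq:tame} and Lemma~\ref{lem:filter},
\begin{equation}\label{eq:g}
\norm{g}\leq3,\qquad\norm{(I-H)g}\leq0.01,\qquad\norm{(I-Q_k)g}\leq3\delta\quad\text{for all }k\geq k_* .
\end{equation}
The next lemma says that one round lowers the level by a factor of four, and adds very little error.

\begin{lemma}\label{lem:round}
Suppose that a round of the loop starts with a sketch $(R,s)$ of level $k$ such that $\norm{Rs-g}\leq\eta\leq1$. With probability $1-O(1/\ln\gamma)$, the round either finds an acceptable set, or ends with a sketch $(Q,s')$ of level $k'$ such that $\norm{Qs'-g}\leq\eta+15\delta$.
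\end{lemma}
\begin{proof}
We may assume that \eqref{eq:screen} holds, with $k'$ in place of $k$, for both distributions that are screened. We have $|Q|\leq\Gamma$ and $e^{-k'}\leq\Gamma^{-1/(4\alpha)}\leq\Gamma^{-100}$. By Lemma~\ref{lem:filter}(i), an endpoint $w$ from either distribution satisfies
\begin{equation}\label{eq:damp}
\E\norm{Q\be_w}^2\leq2\Gamma^{-98}.
\end{equation}

First we analyze $a$. Clearly $\norm{a}_1\leq\Gamma^4\sqrt\gamma$. By \eqref{eq:var} and \eqref{eq:damp},
\[ \E\norm{a-Rs}^2\leq\Gamma^8,\qquad\E\norm{Q(a-Rs)}^2\leq2\Gamma^{-90}. \]
Since $\norm{Rs}\leq4$, with probability $1-O(1/\Gamma)$ we have $\norm{a}\leq\Gamma^5$ and $\norm{Q(a-Rs)}\leq\delta$. Condition on such an $a$, and put $b:=Qa$ and $c:=\bar Q|a|$. By \eqref{eq:g},
\begin{equation}\label{eq:b}
\norm{b-g}\leq\norm{Q(a-Rs)}+\norm{Q(Rs-g)}+\norm{(I-Q)g}\leq\eta+4\delta .
\end{equation}
In particular $\norm{b}\leq5$.

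Next we analyze the weights. For any vertex $w$, let $\hat b(w)$, $\hat c(w)$ and $\omega(w)$ be the random variables that line 6 would compute at $w$. Put $\err(w):=|\hat b(w)-b(w)|+|\hat c(w)-c(w)|$. By \eqref{eq:back},
\begin{equation}\label{eq:err}
\E\norm{\err}^2\leq4|Q|^2\norm{a}^2/\Gamma^{15}\leq4\Gamma^{-3}\leq\delta^2 .
\end{equation}
We have $|\omega|\leq1$ and $\hat c\,\omega=\tau_{\theta_0}\hat b$, and $\omega$ vanishes unless $|\hat b|>\theta_0$. Hence, pointwise,
\begin{equation}\label{eq:pointwise}
|c\,\omega-\tau_{\theta_0}b|\leq\err,\qquad c\,|\omega|\leq(|b|+\err)\,\one[\,|b|+\err>\theta_0\,]\leq(|b|+\err)^2/\theta_0 .
\end{equation}
The vertices $w_i$ have density $c/W$, where $W:=|Q|\norm{a}_1\leq\Gamma^5\sqrt\gamma$. So the new function $s'$ has mean $z:=c\,\E\omega$. By \eqref{eq:err} and \eqref{eq:pointwise},
\[ \norm{z-\tau_{\theta_0}b}\leq\delta,\qquad\E\norm{s'}_1\leq\bigl\lVert c\,\E|\omega|\bigr\rVert_1\leq36\sqrt{\gamma\ln\gamma}. \]
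By \eqref{eq:var} and \eqref{eq:damp}, we also have $\E\norm{Q(s'-z)}^2\leq2\Gamma^{-98}W^2/N\leq2\Gamma^{-73}$.

Recall that $M_{k'}\geq\ln\gamma$. By Markov's inequality, with probability $1-O(1/\ln\gamma)$ we have $\norm{s'}_1\leq M_{k'}^2\sqrt\gamma$ and $\norm{Q(s'-z)}\leq\delta$. The first bound shows that $(Q,s')$ is a sketch of level $k'$. The second, together with \eqref{eq:tame}, \eqref{eq:g} and \eqref{eq:b}, gives
\begin{align*}
\norm{Qs'-g}&\leq\norm{Q(s'-z)}+\norm{z-\tau_{\theta_0}b}+\norm{\tau_{\theta_0}b-\tau_{\theta_0}g}+\norm{\cl_{\theta_0}g}+\norm{(I-Q)g}\\
&\leq\delta+\delta+(\eta+4\delta)+5\delta+3\delta\leq\eta+15\delta .\qedhere
\end{align*}
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:lift}]
Each round divides $k$ by at least $3$, so there are at most $\ln\ln\gamma$ rounds. Since $\Gamma^{15}\leq\gamma$, a round uses $O(\gamma)$ walks of length $O(r\ln\gamma)$. Since $e^{2k'}=O(\sqrt\gamma)$, its calls to $\Screen$ take time $O(\sqrt\gamma\,r^2\polylog\gamma)$. When the loop ends, $\ln\gamma\leq M_k\leq\ln^4\gamma$. The time bound follows.

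If $s$ is tame, then $(BQ_{k_0},s)$ is a sketch of level $k_0$ that represents $g$ exactly. By Lemma~\ref{lem:round}, with probability $1-o(1)$ we either find a set during the loop, or leave the loop with a sketch such that $\norm{Rs-g}\leq15/\ln\ln\gamma$. In the second case, line 9 has $\E\norm{a-Rs}^2\leq1/M_k$. So $\norm{a-g}\leq0.02$ with probability $1-o(1)$.

In that event $\norm{x}\geq\norm{g}-\norm{\cl_{\theta_1}g}-0.02\geq1/3$. The support of $x$ has volume at most $\norm{a}^2/\theta_1^2\leq1600\gamma$, so $\norm{x}_1\leq40\sqrt\gamma\norm{x}$. Since $\langle x,a\rangle\geq\norm{x}^2$, equation \eqref{eq:g} gives
\[ 3\norm{Hx}\geq\langle x,Hg\rangle\geq\langle x,a\rangle-0.03\norm{x}\geq0.3\norm{x}. \]
Finally $H|x|\geq|Hx|$ pointwise. So the density $y:=|x|/\norm{x}_1$ satisfies $\norm{Hy}^2\geq0.01\norm{y}^2\geq1/(160000\gamma)$, and Lemma~\ref{lem:extract} applies.
\end{proof}

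\section{Approximating the Expansion Profile with Few Queries}\label{sec:search}
In this section we find a tame function from a single starting vertex, and we prove Theorem~\ref{thm:profile}. We first show that a few sampled vertices contain a tame subset, and then that such a subset can be recognized.

Call a vertex $w$ \emph{diffuse} if $\norm{H^{k_0}\be_w}^2\leq4/\gamma$, and \emph{trapped} if $\norm{H^{k_0}\be_w}^2\geq1/\gamma$. Every vertex is at least one of the two. By Lemma~\ref{lem:extract}, a trapped vertex yields an acceptable set.

Let $p$ be a density and $W\leq M^2\sqrt\gamma$. A function $\psi$ is a \emph{witness for $(p,W)$} if its support has volume at most $\gamma$, and
\begin{equation}\label{eq:witness}
1\leq\norm{\psi}\leq2,\qquad\langle\psi,(I-H)\psi\rangle\leq\frac{\beta}{6400}\norm{\psi}^2,\qquad0\leq\psi\leq\min\Bigl(Wp,\frac{M^4}{\sqrt\gamma}\Bigr).
\end{equation}

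\begin{lemma}\label{lem:sample}
Let $\psi$ be a witness for $(p,W)$. Draw $m:=\lceil M^{10}\rceil$ independent vertices $u_1,\dots,u_m$ from $p$, and put each $i$ in a set $J$ independently with probability $\psi(u_i)/(Wp(u_i))$. With probability $1-o(1)$, either some $u_i$ is not diffuse, or $s:=\frac Wm\sum_{i\in J}\be_{u_i}$ is strictly tame.
\end{lemma}
\begin{proof}
Let $X$ be the set of vertices that are not diffuse, and let $\rho$ be its probability under $p$. If $\rho\geq M^{-9}$, then some $u_i$ lies in $X$ with probability at least $1-e^{-M}$.

Otherwise $\norm{\psi\one_X}^2\leq M^4\gamma^{-1/2}W\rho\leq M^{-3}$. Let $s^\circ$ be $s$ without the terms that have $u_i\in X$, so that $\E s^\circ=\psi-\psi\one_X$. Write $Q:=Q_{k_0}$. By \eqref{eq:var} and Lemma~\ref{lem:filter}(i),
\[ \E\norm{Q(s^\circ-\E s^\circ)}^2\leq\frac{W^2}{m}\cdot\frac{4M^2}{\gamma}\leq4M^{-4}. \]
Hence $\norm{Q(s^\circ-\psi)}\leq\delta$ with probability $1-o(1)$. If all the $u_i$ are diffuse, then $s=s^\circ$.

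It remains to check that $\norm{Q(s-\psi)}\leq\delta$ implies that $s$ is strictly tame. Let $h=Qs$ and $g=Bh$. Then $\norm{h}\leq2+\delta$. By Lemma~\ref{lem:filter}(ii) and (iii), $\norm{g-B\psi}\leq3\delta$ and $\norm{B\psi-\psi}\leq0.05\norm{\psi}$. So $\norm{g}\geq0.9$ and
\[ \norm{\cl_{\theta_1}g}\leq\norm{\cl_{\theta_1}\psi}+\norm{g-\psi}\leq\theta_1\sqrt\gamma+0.1+3\delta\leq0.3 . \]
Finally $\norm{\cl_{\theta_0}B\psi}^2\leq\theta_0|B|\norm{\psi}_1\leq2|B|/\sqrt{\ln\gamma}\leq\delta^2$, and thus $\norm{\cl_{\theta_0}g}\leq4\delta$.
\end{proof}

Next we construct a witness from the walk that is killed when it leaves $U$. Its density may have tall spikes that a small sample would miss. For this reason we follow its $3/2$-norm instead of its $2$-norm. Put $T:=k_0r$, and let $U':=U^{2T}$ be the set from Proposition~\ref{prop:rem}.

\begin{lemma}\label{lem:witness}
Let $\mu(U)\leq\gamma$ and $\phi(U)\leq\phi$, and let $v\in U'$ be diffuse. For at least $9/10$ of the integers $t\in[T,2T)$, there is a witness for $(P^t\be_v,M^2\sqrt\gamma)$.
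\end{lemma}
\begin{proof}
Let $f_0:=\be_v$ and $f_{t+1}:=\one_U\cdot Pf_t$. Then $f_t\leq P^t\be_v$ and $\norm{f_t}_1=\rem(v,t,U)$. Put $\Phi_t:=\sum_ud(u)f_t(u)^{3/2}$.

For $x\geq y\geq0$ with $x>0$, the second derivative of $z^{3/2}$ is at least $\frac34x^{-1/2}$ on $(y,x)$. Also $x^{3/4}-y^{3/4}\leq x^{-1/4}(x-y)$. Therefore
\[ x^{3/2}+y^{3/2}-2\Bigl(\frac{x+y}2\Bigr)^{3/2}\geq\frac3{16}\bigl(x^{3/4}-y^{3/4}\bigr)^2 . \]
Now $Pf(u)$ is the average of $(f(u)+f(w))/2$ over the neighbors $w$ of $u$. Applying Jensen's inequality and summing over the edges, we get
\begin{equation}\label{eq:dissip}
\Phi_t-\Phi_{t+1}\geq\tfrac38\,\cE\bigl(f_t^{3/4}\bigr).
\end{equation}

Since $v$ is diffuse, $\norm{f_t}^2\leq4/\gamma$ for $t\geq T$. By Cauchy--Schwarz, $\Phi_T\leq2/\sqrt\gamma$. By Proposition~\ref{prop:rem}, $\norm{f_{2T}}_1\geq\frac1{200}e^{-4\phi T}\geq1/M$. By H\"older's inequality on $U$, $\Phi_{2T}\geq\norm{f_{2T}}_1^{3/2}/\sqrt\gamma$. Thus $\ln(\Phi_T/\Phi_{2T})\leq6\phi T+9$. So at least $9/10$ of the $t\in[T,2T)$ have $\ln(\Phi_t/\Phi_{t+1})\leq60\phi+90/T$. Fix such a $t$, and write $f:=f_t$. By \eqref{eq:dissip},
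\[ \cE(f^{3/4})\leq(160\phi+240/T)\,\Phi_t,\qquad\norm{f^{3/4}}=\Phi_t^{1/2}\geq M^{-3/4}\gamma^{-1/4}. \]

We truncate $f$ at $\lambda_-:=M^{-2}/\gamma$ and $\lambda_+:=M^4/\gamma$. Let $\psi_0:=\max\bigl(\min(f,\lambda_+)^{3/4}-\lambda_-^{3/4},0\bigr)$. Then $\cE(\psi_0)\leq\cE(f^{3/4})$, and
\[ \norm{f^{3/4}-\psi_0}\leq\lambda_-^{3/4}\sqrt\gamma+\lambda_+^{-1/4}\norm{f}\leq(M^{-3/2}+2M^{-1})\gamma^{-1/4}\leq0.1\,\Phi_t^{1/2}. \]
So $\psi:=\psi_0/\norm{\psi_0}$ is supported on $U$ and has $\cE(\psi)\leq200\phi+300/T$. Since $I-H\preceq r(I-P)$, we get $\langle\psi,(I-H)\psi\rangle\leq200r\phi+300/k_0\leq\beta/6400$. The bounds $\psi_0\leq\lambda_+^{3/4}$ and $\psi_0\leq\lambda_-^{-1/4}f$ give $\psi\leq M^4/\sqrt\gamma$ and $\psi\leq M^2\sqrt\gamma\,P^t\be_v$.
\end{proof}

We estimate inner products by collisions. Let $p,q$ be densities, and let $\hat p,\hat q$ be independent empirical densities of $N_0:=\lceil\sqrt\gamma M^{80}\rceil$ samples from each. The \emph{collision estimate} of $\langle p,q\rangle$ is $\langle\hat p,\hat q\rangle$.

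\begin{lemma}\label{lem:collide}
If $\sigma\geq\max(\norm{p}^2,\norm{q}^2,1/\gamma)$, the collision estimate is unbiased and has variance at most $3\sigma^2M^{-80}$.
\end{lemma}
\begin{proof}
The estimate is the average of the $N_0^2$ variables $\one[X_i=Y_j]/d(X_i)$, where $X_i$ and $Y_j$ are the samples. Each has mean $\langle p,q\rangle$ and second moment at most $\langle p,q\rangle\leq\sigma$. Two of them that share one index have a product of mean $\langle p,q^2\rangle$ or $\langle p^2,q\rangle$. Both are at most $\sigma^{3/2}$, because $\max_v|f(v)|\leq\norm{f}$ for every $f$. So the variance is at most $\sigma/N_0^2+2\sigma^{3/2}/N_0\leq3\sigma^2M^{-80}$.
\end{proof}

To \emph{test} a vertex $w$, we compute the collision estimate of $\norm{H^{k_0}\be_w}^2$, and we \emph{flag} $w$ if it is at least $2/\gamma$. Apply Lemma~\ref{lem:collide} with $\sigma=\max(\norm{H^{k_0}\be_w}^2,1/\gamma)$. The error is at most $\sigma/4$, except with probability $48M^{-80}$. In that case the test is \emph{correct}: a flagged vertex is trapped, and an unflagged vertex is diffuse.

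\begin{algorithm}[htb]
\caption{$\Search(v)$}\label{alg:search}
\begin{algorithmic}[1]
\STATE Pick an integer $t\in[T,2T)$ uniformly. Draw $u_1,\dots,u_m$ from $P^t\be_v$, where $m=\lceil M^{10}\rceil$.
\STATE Let $R:=BQ_{k_0}$. Draw the endpoints $w_1,\dots,w_{m'}$ of $m':=\lceil M^{21}\rceil$ forward samples of $(R,\frac1m\sum_i\be_{u_i})$.
\STATE Test $v$, all the $u_i$ and all the $w_l$. If some vertex is flagged, return it.
\STATE For every $i$, every $w\in\{u_1,\dots,u_m,w_1,\dots,w_{m'}\}$ and every $2k_0\leq j\leq16k_0$, compute the collision estimate of $(H^j\be_{u_i})(w)=\langle H^{j-k_0}\be_{u_i},H^{k_0}\be_w\rangle$.
\STATE For every $J\subseteq[m]$, let $s_J:=\frac{M^2\sqrt\gamma}{m}\sum_{i\in J}\be_{u_i}$. Estimate the squares of the four norms in \eqref{eq:tame} for $s_J$, as in the proof of Proposition~\ref{prop:search}. If all four squared inequalities appear to hold with slack at least $\delta^2$, return $s_J$.
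\end{algorithmic}
\end{algorithm}

\begin{proposition}\label{prop:search}
The procedure $\Search(v)$ makes $O(\gamma^{1/2+\eps}r)$ queries and takes time $O(\gamma^{1/2+\eps}r+2^{\gamma^\eps})$. With probability $1-o(1)$, anything that it returns is a trapped vertex or a tame function. If $\mu(U)\leq\gamma$, $\phi(U)\leq\phi$ and $v\in U'$, it returns something with probability at least $0.9-o(1)$.
\end{proposition}
\begin{proof}
There are at most $M^{32}$ collision estimates, and each uses $2N_0$ walks of length at most $16k_0r$. This costs at most $\sqrt\gamma M^{114}r\leq\gamma^{1/2+\eps}r$. Line 5 makes no queries, and takes time $2^mM^{O(1)}\leq2^{\gamma^\eps}$.

With probability $1-o(1)$ all tests are correct. Suppose that no vertex is flagged, so that all of them are diffuse. By Lemma~\ref{lem:collide} with $\sigma=4/\gamma$, each estimate in line 4 is within $M^{-20}/\gamma$ of the truth, except with probability $48M^{-40}$. So with probability $1-o(1)$ all of them are. We now show how to estimate the four squared norms to within $O(1/M)$, for all $J$ at once.

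Fix $J$, and let $h=Q_{k_0}s_J$ and $g=Rs_J$. Each of them is a linear combination of functions $H^j\be_{u_i}$ with $3k_0\leq j\leq8k_0$. The coefficients have total absolute value at most $W_1:=M^4\sqrt\gamma$. Expanding the squares, we obtain $\norm{h}^2$ and $\norm{g}^2$ to within $W_1^2M^{-20}/\gamma\leq1/M$.

Let $\pi$ be the density of the vertices $w_l$. Then $|g|\leq W_1\pi$ pointwise. For $\theta\in\{\theta_0,\theta_1\}$ put
\[ \pi_0:=\frac1{M^9\gamma},\qquad G(y,z):=\frac{\min(y^2,\theta^2)}{\max(z,\pi_0)} . \]
The mean of $G(g(w_l),\pi(w_l))$ differs from $\norm{\cl_\theta g}^2$ by at most
\[ \sum_{w:\,\pi(w)<\pi_0}d(w)g(w)^2\leq W_1^2\pi_0=1/M . \]
This random variable lies in $[0,\theta W_1]\subseteq[0,M^4]$. By Hoeffding's inequality, its average over $l$ is within $1/M$ of its mean, except with probability $2\exp(-2M^{11})$. A union bound covers the $2^{m+1}$ choices of $(J,\theta)$.

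The algorithm computes this average from the estimates of line 4. They give $\pi(w_l)$ to within $M^{-20}/\gamma$, and $g(w_l)$ to within $W_1M^{-20}/\gamma$. The function $G$ is $(2\theta/\pi_0)$-Lipschitz in $y$ and $(\theta^2/\pi_0^2)$-Lipschitz in $z$. Since $\theta\leq\gamma^{-1/2}$, the additional error is at most $2M^{-7}+M^{-2}\leq1/M$.

All errors are thus $O(1/M)=o(\delta^2)$. So every $s_J$ that passes line 5 is tame, and every strictly tame $s_J$ passes.

Now let $v\in U'$. If $v$ is not diffuse, it is flagged. Otherwise, by Lemmas~\ref{lem:witness} and~\ref{lem:sample}, with probability at least $0.9-o(1)$ either some $u_i$ is not diffuse, or some $s_J$ is strictly tame. In both cases $\Search$ returns something.
\end{proof}

\thmprofile*
\begin{proof}
Outside the trivial cases of Section~\ref{sec:par}, run $\Search(v)$ and accept if it returns something. The query bound and the first claim follow from Proposition~\ref{prop:search}. For the second claim, note that a trapped vertex makes $\Extract$ succeed with positive probability, and a tame function does the same for $\Lift$. So the existence of either one implies that $G$ has an acceptable set. If there is no such set, the algorithm rejects with probability $1-o(1)$.
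\end{proof}

\section{Local Graph Clustering at the Cheeger Bound}
The two clustering algorithms now follow. They differ only in where the tame function comes from.

\thmlocal*
\begin{proof}
Outside the trivial cases of Section~\ref{sec:par}, run $\Search(v)$. If it returns a vertex $w$, run $\Extract(\be_w,k_0,\gamma)$. If it returns a function $s$, run $\Lift(s)$. For $v\in U'$, Proposition~\ref{prop:search}, Lemma~\ref{lem:extract} and Proposition~\ref{prop:lift} show that we obtain an acceptable set with probability at least $0.9-o(1)\geq2/3$. The bounds on queries and time follow from the same statements, since $r\leq1/\phi$ and $\eps\leq1/4$.
\end{proof}

\thmseeds*
\begin{proof}
We run the procedure below with $\gamma$ replaced by each of $1,e,e^2,\dots,e^{\lceil\ln\gamma\rceil}$, and we return the first acceptable set that is found. This costs a logarithmic factor. It suffices to analyze the run in which $\gamma/e<\mu(U)\leq\gamma$. In the trivial cases of Section~\ref{sec:par} we use only the first seed.

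Otherwise, let $u_1,\dots,u_m$ be the first $m=\lceil M^{10}\rceil$ seeds; we have been given at least this many. Test each of them. If some $u_i$ is flagged, run $\Extract(\be_{u_i},k_0,\gamma)$ for one such $i$. If none is, run $\Lift(s)$ with $s:=\frac{\sqrt\gamma}{m}\sum_i\be_{u_i}$. The tests take time $O(\gamma r)$, so the run takes time $O(\gamma r^2\polylog\gamma)$.

The seeds have density $p:=\one_U/\mu(U)$. Let $\psi:=\sqrt\gamma\,p$. Then $1\leq\norm{\psi}\leq\sqrt e$ and $\psi\leq e/\sqrt\gamma$, and $\langle\psi,(I-H)\psi\rangle\leq r\cE(\psi)\leq\frac12r\phi\norm{\psi}^2$. So $\psi$ is a witness for $(p,\sqrt\gamma)$, and the set $J$ in Lemma~\ref{lem:sample} is all of $[m]$. With probability $1-o(1)$, therefore, either a trapped seed is flagged or $s$ is tame. Lemma~\ref{lem:extract} and Proposition~\ref{prop:lift} complete the proof.
\end{proof}

\begin{thebibliography}{GKLMS21}
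\bibitem[ABS15]{ABS15} S.~Arora, B.~Barak, and D.~Steurer. Subexponential algorithms for unique games and related problems. \emph{J. ACM}, 62(5), 2015.
\bibitem[ACL06]{ACL06} R.~Andersen, F.~Chung, and K.~Lang. Local graph partitioning using PageRank vectors. In \emph{FOCS}, 2006.
\bibitem[AL08]{AL08} R.~Andersen and K.~Lang. An algorithm for improving graph partitions. In \emph{SODA}, 2008.
\bibitem[AP09]{AP09} R.~Andersen and Y.~Peres. Finding sparse cuts locally using evolving sets. In \emph{STOC}, 2009.
\bibitem[CKL17]{CKL17} S.~O. Chan, T.~C. Kwok, and L.~C. Lau. Random walks and evolving sets: faster convergences and limitations. In \emph{SODA}, 2017.
\bibitem[CWY26]{CWY26} G.~Cui, Z.~Wei, and M.~Yang. Revisiting local push: faster algorithms and optimal query complexity for PageRank and effective resistance. arXiv:2609.12076, 2026.
\bibitem[GKLMS21]{GKLMS21} G.~Gluch, M.~Kapralov, S.~Lattanzi, A.~Mousavifar, and C.~Sohler. Spectral clustering oracles in sublinear time. In \emph{SODA}, 2021.
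\bibitem[GR00]{GR00} O.~Goldreich and D.~Ron. On testing expansion in bounded-degree graphs. ECCC TR00-020, 2000.
\bibitem[GR02]{GR02} O.~Goldreich and D.~Ron. Property testing in bounded degree graphs. \emph{Algorithmica}, 32(2), 2002.
\bibitem[Her71]{Her71} O.~Herrmann. On the approximation problem in nonrecursive digital filter design. \emph{IEEE Trans. Circuit Theory}, 18(3), 1971.
\bibitem[IPW11]{IPW11} P.~Indyk, E.~Price, and D.~Woodruff. On the power of adaptivity in sparse recovery. In \emph{FOCS}, 2011.
\bibitem[KL12]{KL12} T.~C. Kwok and L.~C. Lau. Finding small sparse cuts locally by random walk. arXiv:1204.4666, 2012.
\bibitem[LBG16]{LBG16} P.~Lofgren, S.~Banerjee, and A.~Goel. Personalized PageRank estimation and search: a bidirectional approach. In \emph{WSDM}, 2016.
\bibitem[LP15]{LP15} A.~Li and P.~Peng. Testing small set expansion in general graphs. In \emph{STACS}, 2015.
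\bibitem[LXYZ26]{LXYZ26} R.-H. Li, Q.~Xu, Y.~Yang, and J.~Zhou. Nearly optimal personalized PageRank computation. arXiv:2610.06959, 2026.
\bibitem[OT12]{OT12} S.~Oveis Gharan and L.~Trevisan. Approximating the expansion profile and almost optimal local graph clustering. In \emph{FOCS}, 2012. arXiv:1204.2021.
\bibitem[OZ14]{OZ14} L.~Orecchia and Z.~A. Zhu. Flow-based algorithms for local graph clustering. In \emph{SODA}, 2014.
\bibitem[RS10]{RS10} P.~Raghavendra and D.~Steurer. Graph expansion and the unique games conjecture. In \emph{STOC}, 2010.
\bibitem[RST12]{RST12} P.~Raghavendra, D.~Steurer, and M.~Tulsiani. Reductions between expansion problems. In \emph{CCC}, 2012.
\bibitem[ST13]{ST13} D.~A. Spielman and S.-H. Teng. A local clustering algorithm for massive graphs and its application to nearly linear time graph partitioning. \emph{SIAM J. Comput.}, 42(1), 2013.
\bibitem[Ste10]{Ste10} D.~Steurer. \emph{On the complexity of unique games and graph expansion}. PhD thesis, Princeton University, 2010.
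\bibitem[WY26]{WY26} Z.~Wei and M.~Yang. A simple active-set method for PageRank-based local graph clustering. arXiv:2608.16339, 2026.
\bibitem[ZLM13]{ZLM13} Z.~A. Zhu, S.~Lattanzi, and V.~Mirrokni. Local graph clustering beyond Cheeger's inequality. arXiv:1304.8132, 2013.
\end{thebibliography}

\end{document}
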